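# Matrix product and the limits of matrix rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct $k^{1+o(1)}$ points of $\mathbb C^k$ that estimate the noncommutative rank of every linear matrix in $k$ variables, of any size, within a polylogarithmic factor. Hence no rank argument over $\mathbb C$ proves that the exponent $\omega$ of matrix multiplication exceeds 2, even if the argument may first inspect the algorithm's linear forms in one factor. We deduce that $\omega>2$ forces negative answers to two problems in algebra: some Sylvester rank function is not a limit of matrix ranks, and the hom-order on modules does not imply virtual degeneration. The recently announced equality $\omega=9/4$ therefore settles both. Finally, we determine the asymptotic rank per column of tall matrix products exactly.

## 1. Background and results

Write $\langle m,n,N\rangle$ for the product of an $m\times n$ matrix and an $n\times N$ matrix, $R_F$ for tensor rank over $F$, and $\omega$ for the exponent of matrix multiplication over $\mathbb C$.

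Shpilka [Sh] asked whether matrix product has circuits of size $O(n^2)$. He proved $R_{\mathbb F_2}\langle n,n,n\rangle\ge 3n^2-o(n^2)$ by viewing the linear forms that an algorithm applies to its first input as a code. Landsberg [La] proved the same bound over $\mathbb C$. OpenAI proved $\omega\le 9/4$ [O1], and a later preprint [O2] announces the matching lower bound.

I do not improve these bounds for square matrices. The main subject here is what kind of object can certify a superquadratic lower bound. **Only Corollary 4 depends on [O2], whose proof I have not checked.**

### Rank tests

Let $V=\mathbb C^k$, with basis $x_1,\dots,x_k$. A *pencil* is a matrix with entries in $V$. If $L:V\to\mathrm{Hom}(B,C)$ is linear and $A$ is a pencil, let $L(A)$ be the block matrix obtained by applying $L$ entrywise. The *noncommutative rank* of $L$ is
$$\mathrm{nc}(L)=\min_{B'\subseteq B}\bigl(\operatorname{codim}B'+\dim L(V)B'\bigr).$$

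**Theorem 1.** There are vectors $p_1,\dots,p_d\in\mathbb C^k$, with $d\le k\cdot 2^{O((\log\log k)^4)}$, and a number $1\le\rho\le(\log k)^{O(1)}$ with the following property. For every linear map $L$ from $\mathbb C^k$ to complex matrices of any size,
$$\frac1d\sum_{i=1}^d\operatorname{rank}L(p_i)\ \ge\ \frac{\mathrm{nc}(L)}{\rho}.$$

At least $k$ vectors are necessary. The closest earlier argument I know is the combination of scaling and fourth moments in [Lo]. Run with four-wise independent vectors, it needs about $k^2$ of them, which is too many for the applications below.

If $T=\sum_{i\le r} a_i\otimes b_i\otimes c_i$ and $L$ is a linear map from tensors to matrices, then
$$\operatorname{rank}L(T)\le\sum_{i\le r}\max_{b,c}\ \operatorname{rank}L(a_i\otimes b\otimes c).\tag{1}$$
When $L$ is fixed in advance, (1) gives only linear lower bounds for $k\times k\times k$ tensors: at most $8k$ by [EGOW], and at most $2k$ by [Lo].

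These barriers do not cover arguments that first inspect the code $(a_i)$ and then choose $L$. Shpilka's argument inspects the code in this way, and so does Landsberg's combination of substitution and flattening. Over $\mathbb C$ we obtain a barrier for every such choice of $L$.

**Corollary 2.** There is a list $a_1,\dots,a_r\in\mathbb C^k$, with $r=k^{1+o(1)}$, for which (1) holds for every $T\in(\mathbb C^k)^{\otimes3}$ and every $L$.

### Two problems in algebra

A *Sylvester rank function* on a ring [Sc] is a nonnegative real function $\mathrm{rk}$ on its matrices such that $\mathrm{rk}(0)=0$, $\mathrm{rk}(1)=1$, and
$$\mathrm{rk}(AB)\le\min(\mathrm{rk}A,\mathrm{rk}B),\qquad 
\mathrm{rk}\begin{pmatrix}A&C\\0&B\end{pmatrix}\ge\mathrm{rk}\begin{pmatrix}A&0\\0&B\end{pmatrix}=\mathrm{rk}A+\mathrm{rk}B .$$
An $n$-dimensional representation $\pi$ of a complex algebra gives the example $\frac1n\operatorname{rank}\pi(A)$. Call pointwise limits of these examples *matricial*.

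**Problem I.** Is every Sylvester rank function on a finite-dimensional or free complex algebra matricial?

This is the rank analogue of Connes' embedding problem; see [El, AP] for the setting.

For modules $X,X'$ with the same dimension vector, write $X\le_{\rm hom}X'$ if $\dim\mathrm{Hom}(Y,X)\le\dim\mathrm{Hom}(Y,X')$ for all finite-dimensional $Y$. This holds whenever $X$ *virtually degenerates* to $X'$, meaning that $X'\oplus Z$ lies in the orbit closure of $X\oplus Z$ for some $Z$. Riedtmann [Ri] proved the converse for algebras of finite representation type.

**Problem II** (see [Sm]). Does $X\le_{\rm hom}X'$ always imply virtual degeneration?

I know of no earlier answer to either problem over $\mathbb C$.

Let $k=m^2$ and $\Lambda_k=\mathbb C[x_1,\dots,x_k]/(x_1,\dots,x_k)^2=\mathbb C\oplus V$. Let $M$ be the $m\times m$ pencil whose entries are the $k$ variables, and let $P=\mathrm{diag}(p_1,\dots,p_d)$.

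**Theorem 3.**

(a) Every matricial rank function on $\Lambda_k$ satisfies $\mathrm{rk}\,M\le(\rho m/d)\,\mathrm{rk}\,P$.

(b) Some Sylvester rank function on $\Lambda_k$ satisfies $\mathrm{rk}\,M\ge m^2d^{-3/\omega}\,\mathrm{rk}\,P>0$.

(c) If $\omega>2$, the following hold for all large $m$:

- The algebra $\Lambda_k$, the free algebra on $k$ generators, and the group algebra of the free group of rank $k$ all have non-matricial Sylvester rank functions.
- The $k$-arrow Kronecker quiver has representations $X\le_{\rm hom}X'$ such that $X^{\oplus j}$ does not virtually degenerate to $X'^{\oplus j}$ for any $j\ge1$.

In particular, a positive answer to either problem would imply $\omega=2$.

**Corollary 4.** Given the lower bound $\omega\ge 9/4$ of [O2], Problems I and II have negative answers. The rank function in (b) violates the inequality in (a) by a factor of at least $k^{1/6-o(1)}$.

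### Tall products

Our last result shows that Shpilka's question, for product gates, has a positive answer when the second matrix has very many columns. The best earlier upper bounds I know are:

- $n^{1+o(1)}$ multiplications per column for $m=n$ [LR], sharpened to $n^{1+1/(4K)+o(1)}$ when $N=n^K$ [Uz];
- about $3m/2$ per column for $n=2$ [HK], against Yang's lower bound of $m+2$ for $m\ge4$ [Ya].

**Theorem 5.** Over every infinite field, for all $m\ge4$ and $n\ge2$,
$$\lim_{N\to\infty}\frac{R_F\langle m,n,N\rangle}{N}=m+n .$$
Over every field, and for all $m,n$, the limit is at most $3(m+n)$.

## 2. Tools

Three properties of noncommutative rank follow from its definition.

- It is monotone and subadditive in the domain: $\mathrm{nc}(L|_{W+W'})\le \mathrm{nc}(L|_W)+\mathrm{nc}(L|_{W'})$. On a line $\mathbb Cv$ it equals $\operatorname{rank}L(v)$.
- It does not increase when $L$ is replaced by $ULU'$ for fixed matrices $U,U'$. By compactness of Grassmannians, it also does not increase in a limit.
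- For every $m\times m$ pencil $A$, we have $\operatorname{rank}L(A)\le m\cdot\mathrm{nc}(L)$.

Below, $\|\cdot\|$ is the Hilbert–Schmidt norm and $|A|=(A^*A)^{1/2}$. We use three known results.

**Operator scaling** [FR, Gu, GGOW]. If $\mathrm{nc}(L)=r\ge1$, then some limit $L'$ of maps $ULU'$ has $r\times r$ values and satisfies
$$\sum_jL'(x_j)L'(x_j)^*=\sum_jL'(x_j)^*L'(x_j)=I_r.\tag{2}$$
Indeed, $L$ has an $r\times r$ submatrix of full noncommutative rank, and Gurvits' theorem scales it. Equation (2) then holds for every orthonormal basis of $V$.

**Mutually unbiased bases** [WF]. For $k=2^n$ there are $k+1$ orthonormal bases of $\mathbb C^k$ such that $|\langle v,v'\rangle|=k^{-1/2}$ whenever $v,v'$ belong to different bases.

**Quantum-proof extractors** [DPVR]. For large $n$ and $u=\lfloor n/4\rfloor$, there are functions $h_s:\{0,1\}^n\to\{0,1\}^u$, indexed by $s\in S$ with $\log|S|=O(\log^3n)$, having the following property. Suppose a classical–quantum state $XE$ has $H_{\min}(X|E)\ge n/2-9$, and $s$ is uniform and independent. Then $(h_s(X),s,E)$ is within trace distance $1/8$ of (uniform, $s$, $E$).

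We need the extractor only in the following form. Put $k=2^n$ and $\lambda=256/\sqrt k$.

**Lemma 6.** Let $Q_x$, for $x\in\{0,1\}^n$, be positive semidefinite $r\times r$ matrices with $Q_x\le\lambda I$ and $\sum_xQ_x\le I$. For any orthogonal projections $\Pi_{s,y}$,
$$\mathbb E_s\sum_x\operatorname{tr}(\Pi_{s,h_s(x)}Q_x)\le\mathbb E_{s,y}\operatorname{tr}\Pi_{s,y}+r/8 .$$

*Proof.* Add $(I-\sum_{x'} Q_{x'})/k$ to each $Q_x$. This only increases the left side, and now $\sum_x Q_x=I$ and $Q_x\le2\lambda I$.

The state $\sum_x|x\rangle\langle x|\otimes Q_x/r$ has marginal $I/r$ on $E$. Any measurement of $E$ guesses $x$ with probability at most $2\lambda=2^{9-n/2}$. Apply the extractor property to the test that accepts $(y,s,E)$ according to $\Pi_{s,y}$. ∎

## 3. Proof of Theorem 1

The recursion, an uncertainty principle followed by an extractor, is modelled on Indyk's embedding of $\ell_2$ into $\ell_1$ [In] and its quantum interpretation [FHS]. The use of scaling to prove rank bounds goes back at least to [BDWY].

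Let $k=2^n$ with $n$ large. Fix 16 mutually unbiased bases $(v_{\beta x})_{x\in\{0,1\}^n}$, for $1\le\beta\le16$.

Suppose $L$ satisfies (2). Use the singular value decomposition to write
$$L(v_{\beta x})=H_{\beta x}+G_{\beta x},$$
where $H_{\beta x}$ contains the singular values greater than $\sqrt\lambda$ and $G_{\beta x}$ contains the rest. We first show that the large singular values carry little mass.

**Lemma 7.** $\Sigma:=\sum_{\beta,x}\|H_{\beta x}\|^2\le2r$.

*Proof.* Let $i$ range over the pairs $(\beta,x)$, and let $v_{ij}$ be the $j$th coordinate of $v_i$. Put $K_j=\sum_i\overline{v_{ij}}H_i$. Then
$$\Sigma=\sum_i\operatorname{tr}H_i^*L(v_i)=\sum_j\operatorname{tr}K_j^*L(x_j).$$
By Cauchy–Schwarz and (2),
$$\Sigma^2\le r\sum_j\|K_j\|^2\le r\Bigl(\Sigma+k^{-1/2}\sum_{\beta\ne\beta'}\sum_{x,x'}|\operatorname{tr}H_{\beta x}^*H_{\beta'x'}|\Bigr).\tag{3}$$

Any square matrix can be written $H=|H^*|^{1/2}U|H|^{1/2}$ with $U$ unitary. Cauchy–Schwarz therefore gives
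$$|\operatorname{tr}H^*H'|\le(\operatorname{tr}|H||H'|)^{1/2}\,(\operatorname{tr}|H^*||H'^*|)^{1/2}.$$

The nonzero singular values of $H_i$ exceed $\sqrt\lambda$, so $|H_i|\le\lambda^{-1/2}L(v_i)^*L(v_i)$. By (2), for each $\beta$ we have $\sum_x|H_{\beta x}|\le\lambda^{-1/2}I$. Likewise $\sum_x|H^*_{\beta x}|\le\lambda^{-1/2}I$.

One more application of Cauchy–Schwarz bounds each inner sum over $x,x'$ in (3) by $r/\lambda$. There are fewer than 256 pairs $\beta\neq\beta'$, and $\lambda\sqrt k=256$. Thus $\Sigma^2\le r(\Sigma+r)$, which gives $\Sigma\le2r$. ∎

**Lemma 8.** There is a list of $32|S|2^u$ subspaces $W\subseteq\mathbb C^k$, each of dimension $2^{n-u}$, such that every $L$ satisfies
$$\mathbb E_W\,\mathrm{nc}(L|_W)\ge\mathrm{nc}(L)/4 .$$

*Proof.* Define
$$W_{\beta sy}=\mathrm{span}\{v_{\beta x}:h_s(x)=y\}.$$
We first show that $\mathbb E_{\beta,s,y}\,\mathrm{nc}(L|_{W_{\beta sy}})\ge r/2$, where $r=\mathrm{nc}(L)\geq 1$. Passing to the scaled map cannot increase any term of this average, so we may assume (2).

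By the definition of $\mathrm{nc}$, there are orthogonal projections $\Pi_{\beta sy}$ and $\Pi'_{\beta sy}$ whose ranks add up to $\mathrm{nc}(L|_{W_{\beta sy}})$, and such that
$$(I-\Pi_{\beta sy})\,L(w)\,(I-\Pi'_{\beta sy})=0\qquad(w\in W_{\beta sy}).$$
Take $w=v_{\beta x}$ and $y=h_s(x)$. Dropping subscripts,
$$\|L(w)\|^2\le\|\Pi L(w)\|^2+\|L(w)\Pi'\|^2\le2\|H\|^2+\operatorname{tr}(\Pi GG^*)+\operatorname{tr}(\Pi'G^*G).$$

Sum over $x$, and average over $s$ and $\beta$. The left side becomes $r$. By Lemma 7, the first term on the right becomes at most $2\cdot2r/16=r/4$. For each $\beta$, both families $(G_{\beta x}G_{\beta x}^*)_x$ and $(G_{\beta x}^*G_{\beta x})_x$ satisfy the hypotheses of Lemma 6. Therefore
$$r\le\frac r4+\mathbb E_{\beta,s,y}\,\mathrm{nc}(L|_{W_{\beta sy}})+\frac r4 ,$$
as claimed.

It remains to equalize the dimensions. For fixed $\beta$ and $s$, cut the $2^u$ fibres of $h_s$ into pieces of size at most $2^{n-u}$. At most $2^{u+1}$ pieces are needed. Enlarge the pieces, and add arbitrary ones, to obtain exactly $2^{u+1}$ sets of exactly $2^{n-u}$ basis vectors.

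By monotonicity and subadditivity, the sum of the noncommutative ranks on their spans is at least the sum on the original fibres. So the average drops by at most a factor of two. The list does not depend on $L$. ∎

*Proof of Theorem 1.* Apply Lemma 8 recursively inside each subspace, until $n$ falls below an absolute constant. Then take a basis of each remaining subspace. By subadditivity, this last step loses only a constant factor.

There are $O(\log n)$ levels. Each loses a factor of 4, so $\rho=n^{O(1)}$. The factors $2^u$ multiply to at most $2^n$, and the factors $32|S|$ multiply to $2^{O(\log^4n)}$.

For general $k$, choose a surjection $\mathbb C^{2^n}\to\mathbb C^k$ with $2^n<2k$, and take the images of the vectors. ∎

*Proof of Corollary 2.* Choose $a,b,c$ maximizing $\gamma=\operatorname{rank}L(a\otimes b\otimes c)$. By [Lo, Theorem 1.2], $\operatorname{rank}L(T)\le2k\gamma$. Theorem 1, applied to $v\mapsto L(v\otimes b\otimes c)$, gives
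$$\gamma\le\frac\rho d\sum_i\operatorname{rank}L(p_i\otimes b\otimes c).$$
So we may take the list in which each $p_i$ is repeated $\lceil2k\rho/d\rceil$ times. Its length is at most $d+2k\rho=k^{1+o(1)}$. ∎

## 4. Proof of Theorem 3

Theorem 1 gives, for every $L$,
$$\operatorname{rank}L(M)\le m\cdot\mathrm{nc}(L)\le\frac{\rho m}{d}\operatorname{rank}L(P).\tag{4}$$
Taking $L=\pi|_V$ for a representation $\pi$, and passing to limits, proves (a).

### 4.1 Comparisons of pencils give algorithms

Write $A\preceq B$ if the pencil $A$ is a limit of pencils $UBU'$, where $U,U'$ are complex matrices. This is a preorder compatible with $\oplus$. It satisfies
$$A+A'\preceq A\oplus A',\qquad A\oplus B\preceq\begin{pmatrix}A&C\\0&B\end{pmatrix}.$$
The $p_i$ span $V$, as one sees by applying Theorem 1 to linear forms. Hence every pencil is $\preceq P^{\oplus s}$ for some $s$.

**Lemma 9.** If $M^{\oplus t}\oplus Z\preceq P^{\oplus s}\oplus Z$ for some pencil $Z$ and some $t\geq1$, then $s/t\ge m^2d^{-3/\omega}$.

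*Proof.* Choose $s_0$ with $Z\preceq P^{\oplus s_0}$. Applying the hypothesis $j$ times gives $M^{\oplus jt}\preceq P^{\oplus(js+s_0)}$. Put $t'=jt$ and $s'=js+s_0$.

As a tensor, $M^{\oplus t'}$ is $\langle m,m,t'\rangle$. The pencil $P^{\oplus s'}$ is a restriction of $\langle d\rangle\otimes\langle1,1,s'\rangle$, where $\langle d\rangle$ is the diagonal tensor of rank $d$. Multiplying the three cyclic rotations of this comparison, we find that
$$\langle m^2t',m^2t',m^2t'\rangle\quad\text{is a degeneration of}\quad\langle d^3\rangle\otimes\langle s',s',s'\rangle .$$

Asymptotic rank is submultiplicative, is monotone under degeneration, and equals $q^\omega$ on $\langle q,q,q\rangle$; see [BCS]. Thus $(m^2t')^\omega\le d^3s'^{\,\omega}$. Let $j\to\infty$. ∎

### 4.2 An additive function on pencils

Let $\mathcal G$ be the Grothendieck group of pencils under $\oplus$, taken up to permutations of rows and columns. Give it the positive cone $\{[B]-[A]:A\preceq B\}$. For $s,t\ge0$, the inequality $t[M]\le s[P]$ in $\mathcal G$ means precisely that $M^{\oplus t}\oplus Z\preceq P^{\oplus s}\oplus Z$ for some $Z$.

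Define
$$q(g)=\inf\{s/t:\ s\in\mathbb Z,\ t\ge1,\ tg\le s[P]\}.$$
We have $q(g)<\infty$ because every pencil is dominated by a multiple of $P$. Ordinary rank after a generic scalar substitution is additive, monotone, and positive on $M$ and $P$. This shows that $q(g)>-\infty$ and $q([M])>0$.

The function $q$ is subadditive and positively homogeneous. By the Hahn–Banach theorem on $\mathcal G\otimes\mathbb Q$, there is an additive function $\mu:\mathcal G\to\mathbb R$ with $\mu\le q$ and $\mu(M)=q([M])$. This is the standard construction of states on ordered groups [Go, Chapter 4].

The inequality $\mu\le q$ makes $\mu$ monotone and gives $\mu(P)\le1$. By Lemma 9, $\mu(M)\ge m^2d^{-3/\omega}$. Also $\mu(P)>0$, since a multiple of $P$ dominates $M$. Hence
$$\mu(M)\ge m^2d^{-3/\omega}\mu(P)>0.\tag{5}$$

Rescale $\mu$ so that $\mu(x_1\oplus\dots\oplus x_k)\le1/2$. This preserves (5). Every pencil with a single row or a single column is $\preceq x_1\oplus\dots\oplus x_k$. Consequently, deleting a row or column lowers $\mu$ by an amount between $0$ and $1/2$.

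### 4.3 Extension to a Sylvester rank function

Write a matrix over $\Lambda_k$ as $A=A_0+A_1$, where $A_0$ is scalar and $A_1$ is a pencil. Let $A^\flat$ be the pencil induced by $A_1$ from $\ker A_0$ to $\operatorname{coker}A_0$. Define
$$\mathrm{rk}\,A=\operatorname{rank}A_0+\mu(A^\flat).$$

This function agrees with $\mu$ on pencils, is additive on block sums, and has $\mathrm{rk}(0)=0$ and $\mathrm{rk}(1)=1$. Since $V^2=0$, it is unchanged by invertible row and column operations over $\Lambda_k$, and these operations reduce $A$ to $I\oplus A^\flat$. Two axioms remain.

*Products.* We check that deleting a row cannot increase $\mathrm{rk}$.

- If $\operatorname{rank}A_0$ is unchanged, the kernel stays the same and the cokernel is replaced by a quotient. So $\mu(A^\flat)$ does not increase.
- If $\operatorname{rank}A_0$ drops by one, the cokernel stays the same and $A^\flat$ gains one column. So $\mu(A^\flat)$ increases by at most $1/2$.

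Now $\binom{A}{0}$ is row equivalent to $\binom{A}{UA}$. Deleting the upper rows gives $\mathrm{rk}(UA)\le\mathrm{rk}A$. The argument for columns is symmetric.

*Triangular matrices.* Consider $\begin{pmatrix}A&C\\0&B\end{pmatrix}$. Reduce $A$ and $B$ to normal form, and use their identity blocks to clear the corresponding rows and columns of $C$. We may thus assume that $A$ and $B$ are pencils. After scalar changes of basis, $C_0=I_e\oplus0$.

The induced pencil is then block triangular. Its diagonal blocks are $A$ with $e$ rows deleted and $B$ with $e$ columns deleted. So the whole matrix has rank at least
$$e+(\mu(A)-e/2)+(\mu(B)-e/2)=\mathrm{rk}A+\mathrm{rk}B.$$

Thus $\mathrm{rk}$ is a Sylvester rank function, and (5) proves (b).

### 4.4 Proof of (c) and Corollary 4

The ratio of the coefficients in (b) and (a) is
$$\frac{m\,d^{1-3/\omega}}{\rho}\ \ge\ k^{3/2-3/\omega-o(1)}.\tag{6}$$
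It tends to infinity if $\omega>2$, and the exponent is $1/6-o(1)$ if $\omega=9/4$. So the function in (b) is not matricial for large $m$.

Pull this function back to the free algebra, or to the free group algebra along $g_j\mapsto1+x_j$. The pullbacks are not matricial either, since (4) holds for arbitrary matrices $L(x_j)$.

For Problem II, put $s=\lceil\rho m\rceil$ and $X=P^{\oplus s}$. Let $X'$ be $M^{\oplus d}$, padded with zero rows and columns to the size of $X$. By (4),
$$\operatorname{rank}L(X')\le\operatorname{rank}L(X)\qquad\text{for every }L.\tag{7}$$

A $c\times b$ pencil $A=\sum x_jA_j$ is a representation of the Kronecker quiver. Let $Y=(Y_j:Y^1\to Y^2)_j$ be another representation. Let $K$ and $Q$ be the kernel and cokernel of the map $(Y^1)^k\to Y^2$ given by $(y_j)\mapsto\sum Y_jy_j$.

A map $\phi:Y^1\to\mathbb C^b$ extends to a homomorphism $Y\to A$ exactly when $\sum_jA_j\phi(y_j)=0$ for all $(y_j)\in K$. Its extensions form an affine space of dimension $c\dim Q$. Therefore
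$$\dim\mathrm{Hom}(Y,A)=b\dim Y^1+c\dim Q-\operatorname{rank}L_Y(A),$$
where $L_Y(x_j)$ is the transpose of the $j$th projection $K\to Y^1$. By (7), $X\le_{\rm hom}X'$.

If $X^{\oplus j}$ virtually degenerated to $X'^{\oplus j}$, Lemma 9 would give $s/d\ge m^2d^{-3/\omega}$. Since $s\le2\rho m$, this contradicts (6) for large $m$. This proves (c) and Corollary 4. ∎

## 5. Proof of Theorem 5

The function $N\mapsto R_F\langle m,n,N\rangle$ is subadditive. So the limit exists and equals the infimum of $R_F\langle m,n,N\rangle/N$.

**Upper bound over infinite fields.** Introduce $k=mn$ indeterminates $z_{ij}$, and let $N=\binom{D+k}{k}$. Encode the rows of the $n\times N$ input as polynomials $y=(y_1,\dots,y_n)$ of degree at most $D$. For the $m\times n$ input $X=(x_{ij})$, put
$$\ell=\sum_{i,j}x_{ij}z_{ij},\qquad(\nabla y)_i=\sum_j\frac{\partial y_j}{\partial z_{ij}}.$$
The Leibniz rule gives
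$$Xy=\nabla(\ell y)-\ell\,\nabla y.\tag{8}$$
The coefficients of $Xy$ are the entries of the desired product.

The operator $\nabla$ is linear and independent of the inputs, so it uses no product gates. The vector $\ell y$ consists of $n$ polynomials of degree at most $D+1$, and $\ell\nabla y$ consists of $m$ polynomials of degree at most $D$. Each is computed by evaluation and interpolation, with one multiplication per coefficient. Hence
$$R_F\langle m,n,N\rangle\le n\binom{D+1+k}{k}+m\binom{D+k}{k}=N\Bigl(m+n+\frac{nk}{D+1}\Bigr).$$
Let $D\to\infty$.

**Upper bound in characteristic $p$.** Identity (8) also holds modulo the ideal generated by the $z_{ij}^p$, which the partial derivatives preserve. The quotient has dimension $p^k$.

In the monomial basis, multiplication by $\ell$ modulo $(z_{ij}^p-\epsilon z_{ij})$ is an affine function of $\epsilon$. Over $\mathbb F_{p^2}$, this quotient is a product of $p^k$ copies of the field whenever $\epsilon$ is a nonzero $(p-1)$st power. There are $p+1\ge2$ such values, and any two determine the result at $\epsilon=0$. Thus
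$$R_{\mathbb F_{p^2}}\langle m,n,p^k\rangle\le2(m+n)p^k.$$

Pack two columns over $\mathbb F_p$ into one column over $\mathbb F_{p^2}$, and simulate each multiplication by three over $\mathbb F_p$. This gives $R_{\mathbb F_p}\langle m,n,2p^k\rangle\le6(m+n)p^k$, which is $3(m+n)$ per column.

**Lower bound.** Yang [Ya] proved that, over every field,
$$R_F\langle m,2,N\rangle\ge(m+2)N+m-3\qquad(N\ge m\ge4).$$
The usual substitution argument extends this to larger $n$. In an algorithm for $XY$, the linear forms in $Y$ have no common nonzero zero. So some $N$ of them are independent on the last row of $Y$. Choose that row, linearly in the other rows, to make these $N$ forms vanish, and set the last column of $X$ to zero. This shows
$$R_F\langle m,n,N\rangle\ge R_F\langle m,n-1,N\rangle+N.$$
Induction gives $R_F\langle m,n,N\rangle\ge(m+n)N$. ∎

## 6. What remains open

The proof of Theorem 1 uses Hermitian positivity, so it says nothing about finite fields. The rank function in Theorem 3 comes from the Hahn–Banach theorem, and I have no direct construction of it. The algorithm in Theorem 5 needs exponentially many columns, and I do not know how few suffice for linear cost.
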